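\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ED}{\operatorname{ED}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\dg}{\operatorname{diag}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\old}{\mathsf{old}}
\newcommand{\new}{\mathsf{new}}
\newcommand{\E}{\mathbb{E}}

\title{Approximating Edit Distance Within Factor $1+o(1)$\\ in Time Almost Linear in the Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given fast tests for equality of substrings, the algorithm of Landau and Vishkin finds the edit distance $k$ of two strings of length $n$ in about $k^2$ steps. A recent algorithm of OpenAI approximates $k$ within any fixed factor $1+\varepsilon$ in time $n^{1+o(1)}$.

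We show that $(k+1)\,n^{o(1)}$ steps and equality tests suffice for a randomized $(1+o(1))$-approximation. Hence edit distance can be maintained within factor $1+o(1)$, under insertions, deletions and substitutions in both strings, in worst-case time $n^{o(1)}$ per update. The best factor previously known at this speed was $n^{o(1)}$. For static strings the running time is $O(n+k^{1+o(1)})$, which is linear whenever $k\le n^{1-\Omega(1)}$. We also obtain $(1+o(1))$-approximate pattern matching in almost linear time.
\end{abstract}

\section{Introduction}

\noindent{\bf Exact computation.}
Let $\ED(x,y)$ be the least number of insertions, deletions and substitutions that turn $x$ into $y$. Throughout, $n$ bounds the lengths of the strings and $k$ denotes their distance. Dynamic programming finds $k$ in time $O(n^2)$ \cite{WF74}, and this exponent is optimal under the Strong Exponential Time Hypothesis \cite{BI18}. Landau and Vishkin \cite{LV88} achieve time $O(n+k^2)$. Their method only needs to test substrings for equality, so it also applies to strings that have been preprocessed or that change over time. For changing strings, the exact distance can be maintained in time $\widetilde O(n)$ \cite{CKM20}, and even $\widetilde O(k)$ \cite{GK25}, per update.

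\medskip\noindent{\bf Approximation algorithms.}
Andoni, Krauthgamer and Onak \cite{AKO10} obtained a polylogarithmic factor in time $n^{1+\delta}$. Chakraborty, Das, Goldenberg, Kouck\'y and Saks \cite{CDGKS20} were the first to reach a constant factor in truly subquadratic time. That time was lowered to $n^{1+\delta}$, first for distant strings \cite{BR20,KS20} and then for all strings \cite{AN20}. Mao and Rubinstein \cite{MR26} reached factor $1+\varepsilon$ in time $n^2/2^{\log^{\Omega(1)}n}$, and a recent preprint of OpenAI \cite{OAI26} reaches it in time $n^{1+o(1)}$ for every fixed $\varepsilon$.

These algorithms speed up the $n^2$ dynamic program. Much less is known about speeding up the $k^2$ term of Landau and Vishkin. Goldenberg, Rubinstein and Saha \cite{GRS20} began the study of edit distance for preprocessed strings, where query time $k\,n^{o(1)}$ is known with approximation factor $n^{o(1)}$ \cite{BCFN22}. For changing strings, Kociumaka, Mukherjee and Saha \cite{KMS23} maintain an $n^{o(1)}$-approximation in amortized time $n^{o(1)}$. To our knowledge no constant factor was known with subpolynomial update time. For factor $1+\varepsilon$, one can either use \cite{GK25} or rerun \cite{OAI26} every $\varepsilon k$ updates, and the better choice costs $n^{1/2+o(1)}$ per update.

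\medskip\noindent{\bf Our results.}
Logarithms are binary. Put
\[
\varepsilon_n=(\log n)^{-1/53},\qquad \mu=\frac{\log\log\log n}{\log\log n}.
\]
A \emph{$\lambda$-approximation} of $k$ is a number in $[k,\lambda k]$. Symbols are integers of $O(\log n)$ bits, and we work on a word RAM. ``With high probability'' means with probability at least $1-n^{-c}$, for a constant $c$ of our choice.

\begin{theorem}\label{thm:apps}
There are randomized algorithms that, with high probability, give $(1+O(\varepsilon_n))$-approximations within the following bounds.
\begin{enumerate}
\item \emph{(Dynamic strings.)} For two initially empty strings that undergo polynomially many insertions, deletions and substitutions, and always have length at most $n$, the edit distance is reported after each update in worst-case time $n^{O(\mu)}$. The updates may depend on earlier answers.
\item \emph{(Static strings.)} The distance $k=\ED(x,y)$ is approximated in time $O(n+k^{1+o(1)})$.
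\item \emph{(Pattern matching.)} For a pattern $x$ and a text $y$, the values $\min_i\ED(x,y(i..j])$ for all $j$ are approximated in total time $n^{1+O(\mu)}$.
\end{enumerate}
\end{theorem}

Here $y(i..j]=y_{i+1}\cdots y_j$. All three parts come from one statement. An \emph{equality query} asks whether a given substring of $x$ equals a given substring of $y$, and counts as one step.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that accesses $x$ and $y$ only through equality queries and, with high probability, outputs a $(1+2\varepsilon_n)$-approximation of $k=\ED(x,y)$ in $(k+1)\,n^{O(\mu)}$ steps.
\end{theorem}

The algorithm returns a number, not an alignment. Its bounds are asymptotic, and the implied thresholds on $n$ are enormous.

The proof uses no theorem of \cite{OAI26}, but it owes its outline to that work. A coarse estimate is improved in passes. Within a pass, tables on a tree decrease from round to round, only a few children are read in the current round, and an online learner chooses how to split the alignment. The use of multiscale straightness of alignments comes from \cite{MR26}. Our coarse estimate rests on the tree distance and precision sampling of \cite{AKO10}, and our learner is Clarkson's reweighting \cite{Cla95}. The main new idea is to sample along the \emph{fronts} of an approximate Landau--Vishkin computation instead of along the positions of $x$. This, together with a distance-sensitive evaluation of the tree distance, replaces $n$ by $k$ in the running time.

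\medskip\noindent{\bf The framework of the algorithm.}
Pad $y$ on both sides with infinitely many copies of a symbol absent from $x$. A \emph{point} $P=(p,d)$ has a \emph{position} $\pos P=p\in\{0,\dots,|x|\}$ and a \emph{diagonal} $\dg P=d\in\mathbb Z$. It stands for position $p$ of $x$ and position $p+d$ of $y$. The usual alignment edges lead from $(p,d)$ to $(p,d+1)$ and to $(p+1,d-1)$ at cost $1$, and to $(p+1,d)$ at cost $0$ if $x_{p+1}=y_{p+1+d}$ and $1$ otherwise. We add an edge to $(p,d-1)$ of cost $1$ and a backward edge to $(p-1,d)$ of cost $0$.

Let $\dist$ be the directed distance in this graph. It obeys the triangle inequality, and $\dist(P,(p,d))$ is nondecreasing in $p$. Say that $(p',d')$ is \emph{ahead of} $(p,d)$ if $p'>p$ and $p'+d'>p+d$.

\begin{proposition}\label{prop:dist}
If $P'=(p',d')$ is ahead of $P=(p,d)$, then $\dist(P,P')=\ED(x(p..p'],\,y(p+d..p'+d'])$. Otherwise $\dist(P,P')=|d-d'|$.
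\end{proposition}

\begin{proof}
Let $\varphi(P')$ be the claimed value. In the first case an optimal alignment attains it. In the second case, if $p'>p$ take $p'-p$ deletion edges, and if $p'\le p$ take backward edges; then change the diagonal. Conversely, $\varphi$ grows along an edge by at most the cost of the edge. If the head of the edge is not ahead of $P$, this holds because $\varphi(Q)\ge|\dg Q-d|$ for all $Q$. Otherwise both values are edit distances, and the claim follows from the standard recurrence and the inequalities $\ED(v,w)\le\ED(va,wb)$ and $\ED(v,w)\le \ED(v,wb)+1$ for letters $a,b$.
\end{proof}

So it suffices to approximate $\dist$. A distance $k$ can be computed exactly in $O((k+1)^2\log n)$ steps by \cite{LV88} and binary search. Our algorithm has two components. The \emph{coarse algorithm} achieves a factor $\alpha=2^{O((\log\log n)^2)}$. The \emph{refinement algorithm} takes a $\lambda$-approximation algorithm, and a slightly better one that is valid only for much smaller distances, and extends the better guarantee to larger distances.

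\medskip\noindent{\bf Parameters and conventions.}
We assume that $n$ exceeds a sufficiently large constant. All constants hidden in $O(\cdot)$ are absolute, apart from their dependence on the exponent $c$ above. Let $M$ be the least even integer with $M\ge(\log n)^{1/53}$, and set
\begin{gather*}
T=M^{40},\qquad m=M^T,\qquad G=M^{56},\qquad L=Gm,\qquad \eta=M^{-12},\qquad \xi=M^{-6},\\
\gamma=\lfloor M/\log M\rfloor/M,\qquad q=\lceil\log^4M\rceil,\qquad R=10\gamma T,\qquad
b=2^{\lceil(\log\log n)^2\rceil},\qquad \alpha=9b\lceil\log n\rceil .
\end{gather*}
Note that $\log m=M^{40}\log M$, whereas $\log\alpha=O(\log^2M)$. Thus any fixed power of $\alpha G\log n$ is at most $m^{\mu}$.

\medskip\noindent{\bf Organization of the paper.}
Section~\ref{sec:overview} explains the refinement algorithm informally, and Section~\ref{sec:refine} states and analyzes it. Section~\ref{sec:coarse} gives the coarse algorithm. Section~\ref{sec:sum} combines the two and derives Theorem~\ref{thm:apps}.

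\section{Refinement algorithm: Detailed overview}\label{sec:overview}

We want to estimate $k=\dist(P,P')$. We have an oracle $\old$ with factor $\lambda$, which we may call $m^{O(1)}$ times. We also have an oracle $\new$ with factor $\lambda'\approx\lambda/(1+\eta)$, for pairs at distance about $k/m$. A call to $\new$ costs about $k/m$, so we can afford only $m^{1+o(1)}$ such calls. Our target is a factor much closer to $\lambda'$ than to $\lambda$.

\medskip\noindent{\bf Finding where the edits are.}
If $k$ were close to $n$, we could cut $x$ into $m$ equal pieces and sample them. When $k\ll n$, the edits may occupy a tiny part of $x$, and different alignments put them in different places. So we first run a Landau--Vishkin process with $\old$. Its $s$-th \emph{front} records, for each diagonal of a grid, how far one can get in $s$ steps of equal estimated cost.

An optimal path crosses at most one front per unit of true cost, for a suitable unit. If it crosses noticeably fewer, the process itself already gives a $\lambda'$-approximation. Otherwise the cost of the path is spread almost uniformly over the fronts. Moreover, the fronts spread across diagonals faster than the path can move, because $\lambda>1$. It follows that they cross the path transversally: a front point on a diagonal near the path is really near the path. In the coordinates (front, diagonal), the instance therefore behaves near the optimal path like a dense instance with $m$ columns. A whole column takes $m^{1+o(1)}$ calls to $\new$, so it remains to read only $m^{o(1)}$ columns.

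\medskip\noindent{\bf Reading few columns.}
We put an $M$-ary tree of height $T$ over the columns. Each node keeps a table of distances across its interval, initially taken from $\old$. The tables improve during $R\ll T$ rounds. In each round a node sees the previous tables of all its children, but the current tables of only $q$ random children. Then only $(q+1)^TM^R=m^{o(1)}$ leaves affect the root.

An improvement must thus climb many levels per round, and there are two obstacles. First, a sample certifies the improvement of all but a $2\gamma$ fraction of the children. The rest is seen one round later. Along a typical branch these delays add up to $O(\gamma T)$, which is why $R=10\gamma T$ rounds suffice.

Second, there are too many ways to route a path through the $M$ children to test them all on one small sample. A node tests only a few routes, drawn by Clarkson's rule. Any fixed route beats all of them in only $O(M\log M)$ rounds on average. In those rounds the node falls back on the straight route. The slope of the optimal path is a bounded martingale down the tree, so at a typical node this fallback has relative loss $M^{O(1)}/\sqrt T$. As $T$ is a large power of $M$, the total loss is negligible.

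\section{Refinement algorithm: Pseudo-code and analysis}\label{sec:refine}

\begin{theorem}\label{thm:refine}
There is a number $\zeta=O(M^{-15})$ with the following property. Let
$1+1/M\le\lambda'\le\lambda\le\min\{(1+\eta)\lambda',4\alpha\}$ and let $k=\dist(P,P')$. Let $\old$ and $\new$ be fixed functions on pairs of points such that $\old$ is a $\lambda$-approximation of $\dist$ on pairs at distance at most $23k$, and $\new$ is a $\lambda'$-approximation on pairs at distance at most $k/\sqrt m$. Then the algorithm \emph{Refine}$(P,P')$ below satisfies:
\begin{enumerate}
\item With probability at least $0.9$ it returns a $(1+\zeta)\lambda'$-approximation of $k$.
\item It uses $m^{O(1)}$ steps and calls to $\old$. The sum of $\dist+1$ over its calls to $\new$ is at most $m^{O(\mu)}k$. All calls are within the stated ranges.
\end{enumerate}
\end{theorem}

By Proposition~\ref{prop:dist} we may assume that $\old(X,Y)$ is exact whenever $Y$ is not ahead of $X$.

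\subsection{Pseudo-code}

\noindent\emph{Refine}$(P,P')$:
\begin{enumerate}
\item Let $Z_0=\old(P,P')$. If $P'$ is not ahead of $P$, or if $Z_0\le L^2$, return the exact distance. Otherwise renumber the diagonals so that $P=(p_0,0)$ and $P'=(p_1,d_1)$.
\item Let $g=\lceil 4Z_0/(\lambda'LG)\rceil$, $u=Gg$, $u'=u+g$ and $B=\lambda u'$. If $|d_1|>Lu/2$, return $Z_0$. The \emph{grid diagonals} are the multiples of $g$ in $[-Lu,Lu]$. Let $\bar d$ be the one nearest to $d_1$.
\item Compute the fronts $f_0,\dots,f_{L/2}$ defined below. Let $S$ be the first index with $f_S(\bar d)=p_1$. If there is none, return $Z_0$. Let $Z_1=SB+g$.
\item Build the tree defined below, and compute $Z_2=U_R(\mathrm{root};0,d_*)$, where $d_*$ is $\bar d$ rounded to a multiple of $mu$.
\item Return $\min\{Z_0,\ Z_1,\ Z_2+C M^{-15}\lambda Lu\}$, where $C$ is a sufficiently large constant.
\end{enumerate}
All rounding is to the nearest value, with a fixed rule for ties. In step 2 we have $Z_0/\lambda'\ge LG$, so
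\begin{equation}\label{eq:scale}
4Z_0/\lambda'\le Lu\le 5Z_0/\lambda'\le 10k .
\end{equation}

\medskip\noindent{\bf Fronts.}
Let $X$ be a point with $\pos X\le p_1$, and let $|d-\dg X|\le B$. Call a position $p$ \emph{certified} if $\old(X,(p,d))\le B$. The position $\pos X$ is certified. Let $\operatorname{reach}(X,d)=p_1$ if $p_1$ is certified. Otherwise let $\operatorname{reach}(X,d)$ be a certified $p\in[\pos X,p_1)$ such that $p+1$ is not certified, found by binary search.

Put $f_0(0)=p_0$, and $f_0(d)=-\infty$ on the other grid diagonals. Then put
\[
f_{s+1}(d)=\max\bigl\{\operatorname{reach}((f_s(d'),d'),d):\ d'\text{ a grid diagonal},\ |d-d'|\le B,\ f_s(d')>-\infty\bigr\},
\]
where $\max\emptyset=-\infty$. For every integer $s$ and grid diagonal $d$, let $X(s,d)$ be the point on diagonal $d$ whose position is $p_0$ if $s\le0$, is $p_1$ if $s\ge S$, and is $\max\{f_s(d),p_0\}$ otherwise.

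\medskip\noindent{\bf The tree.}
Draw an offset $o$ uniformly from $\{0,\dots,L/2-1\}$. The root is the interval $[-o,L-o]$, which contains $[0,S]$. Splitting intervals repeatedly into $M$ equal parts gives a tree of height $T$. A node $I$ of height $h$ has length $|I|=\ell_h=GM^h$. Let $\mathcal N_h$ be the set of multiples of $M^hu$ in $[-Lu,Lu]$.

A \emph{state} of a node $I=[s,s']$ of height $h$ is a pair $\sigma=(d,d')\in\mathcal N_h^2$. It stands for the pair of points $X(s,d),X(s',d')$, and we write $\dist(I;\sigma)$, $\old(I;\sigma)$ and $\new(I;\sigma)$ for the values on this pair. The state is \emph{open} if
\[
|d-d'|\le2u|I|\qquad\text{and}\qquad \old(I;\sigma)\le2\lambda u|I| .
\]

\medskip\noindent{\bf The tables.}
We define numbers $U_0(I;\sigma)\ge\dots\ge U_R(I;\sigma)\ge0$. In round $0$, and in all rounds if $\sigma$ is not open, the value is $\old(I;\sigma)$. For an open state of a leaf, the value in rounds $e\ge1$ is $\min\{\old(I;\sigma),\new(I;\sigma)\}$.

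Now let $\sigma=(d,d')$ be an open state of a node $I$ of height $h\ge1$, with children $I_j=[s_{j-1},s_j]$ for $1\le j\le M$. Call a diagonal \emph{accessible} from $\sigma$ if it lies in $\mathcal N_{h-1}$ and within $3u|I|$ of $d$. There are at most $7MG$ of them. A child state is accessible if both its diagonals are. A \emph{route} is a sequence $a=(a_0,\dots,a_M)$ of accessible diagonals with $a_0=d$ and $a_M=d'$. The \emph{straight route} is $a_j=d+j(d'-d)/M$. The cost of route $a$ in child $j$ and round $e$ is
\[
V_e(j,a)=\min_{(c,c')\text{ accessible}}\Bigl[\old\bigl(X(s_{j-1},a_{j-1}),X(s_{j-1},c)\bigr)+U_e(I_j;c,c')+\old\bigl(X(s_j,c'),X(s_j,a_j)\bigr)\Bigr].
\]
For $e\ge1$, its \emph{delayed cost} is
\[
F_e(a)=\max_{A\subseteq[M],\ |A|\le2\gamma M}\Bigl[\sum_{j\in A}V_{e-1}(j,a)+\sum_{j\notin A}V_e(j,a)\Bigr].
\]

For each round $e\ge1$, the node $I$ draws $q$ children independently and uniformly. This sample is shared by all its states. Each open state keeps weights on its routes, initially $1$, and does the following in round $e$.
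\begin{enumerate}
\item[(a)] Draw $R$ routes independently, with probabilities proportional to the weights. These and the straight route are the \emph{candidates}.
\item[(b)] For a candidate $a$ and $t\ge0$, let $\widehat\phi_a(t)$ be the fraction of the $q$ sampled children $j$ with $V_{e-1}(j,a)-V_e(j,a)>t$. Put
\[
\widehat F_e(a)=\sum_{j=1}^MV_{e-1}(j,a)-M\int_0^\infty\max\{\widehat\phi_a(t)-\gamma,0\}\,dt .
\]
\item[(c)] Let $U_e(I;\sigma)$ be the minimum of $U_{e-1}(I;\sigma)$ and of $\max\{\widehat F_e(a),0\}$ over all candidates $a$.
\item[(d)] Double the weight of every route $a$ whose $F_e(a)$ is strictly smaller than that of every candidate.
\end{enumerate}
Distinct nodes use independent coins. Tables are computed on demand and stored. In particular, step (d) of round $e$ is performed only when round $e+1$ of the same node is requested.

\subsection{Properties of the refinement algorithm}

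We prove part 1 of Theorem~\ref{thm:refine}, first the lower bound on the output and then the upper bound.

\medskip\noindent{\bf Successful sampling.}
Define $\phi_a(t)$ like $\widehat\phi_a(t)$, but over all $M$ children. An open state of an internal node is \emph{faulty} if $|\widehat\phi_a(t)-\phi_a(t)|>\gamma$ for some round, some candidate $a$ of that round and some $t$. The sample of a round is independent of the children's tables and of that round's candidates. At most $M$ thresholds $t$ matter. By Hoeffding's inequality, for any fixed offset a given state is faulty with probability at most
\begin{equation}\label{eq:fault}
2MR(R+1)\exp(-2\gamma^2q)=M^{-\omega(1)} .
\end{equation}
The integral $M\int\phi_a$ is the sum of the $M$ decreases $V_{e-1}(j,a)-V_e(j,a)$. The integral $M\int\max\{\phi_a-2\gamma,0\}$ is the same sum without its $2\gamma M$ largest terms. So every candidate of a state that is not faulty satisfies
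\begin{equation}\label{eq:sandwich}
\sum_jV_e(j,a)\le\widehat F_e(a)\le F_e(a).
\end{equation}

\begin{lemma}\label{lem:sound}
With probability at least $0.95$, the output is at least $k$.
\end{lemma}

\begin{proof}
Clearly $Z_0\ge k$. By induction, the points of front $s$ are within distance $sB$ of $P$, so $Z_1\ge k$. We turn to $Z_2$, with the offset fixed.

There are too many states to exclude all faults, so we bound the number that one path can exploit. Fix a height $h$. At a node $I$ of height $h$, let $\Psi_h(I;\sigma)$ be the indicator that $\sigma$ is faulty. At a higher node, let
$\Psi_h(I;\sigma)=\sum_j\max_{\sigma'}\Psi_h(I_j;\sigma')$,
where $\sigma'$ ranges over the at most $W=(7MG)^2$ accessible states; for a state that is not open, let $\Psi_h=0$. We claim that for every node $I$, state $\sigma$ and round $e$,
\begin{equation}\label{eq:deficit}
\dist(I;\sigma)-U_e(I;\sigma)\le\sum_{h\le\operatorname{height}(I)}2\lambda u\ell_h\,\Psi_h(I;\sigma).
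\end{equation}
For leaves and for states that are not open, the left side is at most $0$. For a faulty state it is at most $\old(I;\sigma)\le2\lambda u|I|$. In the remaining case, \eqref{eq:sandwich} shows that $U_e(I;\sigma)$ either equals $\old(I;\sigma)$ or is at least $\sum_jV_{e'}(j,a)$ for some $e'$ and $a$. Then \eqref{eq:deficit} follows by induction and the triangle inequality.

Let $\psi_i$ be the maximum of $\E[2^{\Psi_h}]-1$ over nodes and states of height $h+i$. The subtrees of distinct children are independent, and a maximum of nonnegative numbers is at most their sum. Hence
\[
1+\psi_{i+1}\le(1+W\psi_i)^M .
\]
By \eqref{eq:fault}, this gives $\psi_i=M^{-\omega(1)}$ for $i\le56$. It also gives $\log(1+\psi_{i+1})\le M(\log(1+\psi_i)+\log W)$. Therefore $\log(1+\psi_i)=O(M^{i-56}\log M)$ for all $i$. By Jensen's inequality, $\E\Psi_h=O(M^{T-h-56}\log M)$ at the root. So the right side of \eqref{eq:deficit} at the root has expectation $O(TM^{-56}\log M)\lambda Lu=O(M^{-15})\lambda Lu$.

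The root state starts at $P$ and ends within distance $mu=Lu/G$ of $P'$. Markov's inequality now proves the lemma, if $C$ is large enough.
\end{proof}

\medskip\noindent{\bf The optimal path and the fronts.}
For the upper bound we may assume that step 1 does not return and that $Z_0>\lambda'k$. Then $k<Lu/4$ by \eqref{eq:scale}, so step 2 does not return either. Fix an optimal path from $P$ to $P'$ that uses only alignment edges. Let $N=\lceil k/u\rceil\le L/2$. Cut the path into $N$ pieces of cost at most $u$, and move each cut point to the nearest grid diagonal. This gives points $O_0=P,O_1,\dots,O_N=(p_1,\bar d)$ with nondecreasing positions. Consecutive ones are at distance at most $u'$ in both directions. By \eqref{eq:scale},
\begin{equation}\label{eq:N}
Nu'+g\le(1+O(1/G))\,k .
\end{equation}

For a point $Y$ on a grid diagonal, let $\theta(Y)$ be the least $s$ with $f_s(\dg Y)\ge\pos Y$.

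\begin{claim}
$\theta(O_{\tau+1})\le\theta(O_\tau)+1$ for $0\le\tau<N$.
\end{claim}

\begin{proof}
Let $X$ be the point of front $\theta(O_\tau)$ on the diagonal of $O_\tau$. Backward edges are free, so $\dist(X,O_{\tau+1})\le u'$. Hence on the diagonal of $O_{\tau+1}$ every position from $p_0$ to $\pos O_{\tau+1}$ is certified from $X$. The binary search cannot stop before $\pos O_{\tau+1}$.
\end{proof}

Thus $S=\theta(O_N)$ exists and $1\le S\le N$. If $N\ge(1+\eta)S$, then $Z_1\le\lambda'Nu'+g$ and we are done by \eqref{eq:N}. From now on we assume the opposite, so that $N-S\le\eta L$.

For $0\le s<S$, let $\tau_s$ be the first $\tau$ with $\theta(O_\tau)=s$. Put $\tau_s=0$ for $s<0$ and $\tau_s=N$ for $s\ge S$. Let $Y_s=O_{\tau_s}$. For an interval $I=[s,s']$ with integer endpoints, define its \emph{weight} and its \emph{lag} by
\[
w(I)=\tau_{s'}-\tau_s,\qquad \nu(I)=\sum_{t\in(s,s']\cap[1,S]}(\tau_t-\tau_{t-1}-1).
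\]
The lag is a nonnegative measure of total mass $N-S\le\eta L$. We have $w(I)\le|I|+\nu(I)$, and the points $Y_s,Y_{s'}$ are at distance at most $u'w(I)$ in both directions.

Let $z_s$ be the largest integer $r\ge0$ with $\nu([s-r,s+r])\ge r/(4M)$. Every finite family of intervals has a subfamily with the same union that covers no point more than twice. Apply this to the intervals $[s-z_s,s+z_s]$ with $z_s>0$. Their union has length $O(M\eta L)$, so
\begin{equation}\label{eq:z}
|\{s:z_s>0\}|=O(M\eta L).
\end{equation}

The next lemma is the transversality property from the overview.

\begin{lemma}\label{lem:track}
Let $s$ be an integer and let $d$ be a grid diagonal with $|d-\dg Y_s|\le\Delta u$. Then $X(s,d)$ and $Y_s$ are at distance $O(z_s+M(\Delta+1))\,u$ in both directions.
\end{lemma}

\begin{proof}
Since $\operatorname{reach}(X,d)\ge\pos X$, a position attained by a front on one diagonal is attained by the next front on all grid diagonals within
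\[
v:=g\lfloor B/g\rfloor\ge\Bigl(1+\frac3{4M}\Bigr)u' .
\]
Let $r=z_s+\lceil2M(\Delta+2)\rceil$ and $Y^\pm=Y_{s\pm r}$. Since $r>z_s$,
\[
|d-\dg Y^\pm|\le\Bigl(r+\frac r{4M}+\Delta\Bigr)u'\le\Bigl(r+\frac{3r}{4M}-2\Bigr)u'\le(r-1)v .
\]
We claim that $\pos Y^-\le\pos X(s,d)\le\pos Y^+$.

The first inequality is trivial if $s-r\le0$ or $s\ge S$. Otherwise front $s-r$ attains $\pos Y^-$ on the diagonal of $Y^-$, so front $s$ attains it on $d$. The second inequality is trivial if $s\le0$ or $s+r\ge S$. Otherwise, if it failed, front $s$ would attain $\pos Y^+$ on $d$. Then front $s+r-1$ would attain it on the diagonal of $Y^+$, contradicting $\theta(Y^+)=s+r$.

By Proposition~\ref{prop:dist}, $\dist(X(s,d),Y^-)$ and $\dist(Y^+,X(s,d))$ are therefore just differences of diagonals, and so are $O(ru)$. The distances from $Y^-$ to $Y_s$ and from $Y_s$ to $Y^+$ are $O(ru)$ as well.
\end{proof}

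\medskip\noindent{\bf The comparison tree.}
For a node $I=[s,s']$, let $3I=[s-|I|,s'+|I|]$. Call $I$ \emph{regular} if $\nu(3I)<\xi|I|$, and \emph{live} if it and all its ancestors are regular. The root is live. Let $\mathcal T$ consist of the root and the children of live nodes. Its \emph{terminal} nodes are the live leaves and the irregular nodes of $\mathcal T$. Every $I\in\mathcal T$ has $\nu(I)\le M\xi|I|$, and hence $w(I)\le2|I|$.

If $I$ is live and $s\in I$, then
\begin{equation}\label{eq:zlive}
z_s\le4M\xi|I| .
\end{equation}
To see this, we check that $\nu([s-r,s+r])<r/(4M)$ for all $r>4M\xi|I|$. For $r\le|I|$ this follows from the regularity of $I$. For $|I|<r\le L$, the lowest ancestor of length at least $r$ shows that the lag is below $\xi Mr$. For $r>L$ the lag is at most $\eta L$.

For $I=[s,s']\in\mathcal T$ of height $h$, let $\sigma_I$ be the state obtained by rounding $\dg Y_s$ and $\dg Y_{s'}$ to $\mathcal N_h$. At the root this is the state of step 4. Put
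\[
\err(I)=z_s+z_{s'}+M^{h+1}.
\]
By Lemma~\ref{lem:track}, the two points of $\sigma_I$ are within $O(u\err(I))$ of $Y_s$ and $Y_{s'}$. Hence
\begin{equation}\label{eq:state}
\dist(I;\sigma_I)\le u'w(I)+O(u\err(I)).
\end{equation}
If $I$ is live, the right side is $(1+o(1))u|I|$ by \eqref{eq:zlive}. So $\sigma_I$ is open for every live $I$.

\begin{claim}\label{claim:geometry}
The irregular nodes of $\mathcal T$ have total weight $O(M^{-6}L)$. Moreover, over the choice of the offset, $\E\sum_{I\in\mathcal T}\err(I)=O(M^{-15}L)$.
\end{claim}

\begin{proof}
The irregular nodes of $\mathcal T$ have disjoint interiors and satisfy $|3I|\le3\nu(3I)/\xi$. By the covering fact used for \eqref{eq:z}, their total length is at most $6\eta L/\xi$. This gives the first assertion.

The terms $M^{h+1}$ contribute at most $(T+1)LM/G=O(M^{-15}L)$. Now fix $s$ with $z_s>0$; the numbers $z_s$ do not depend on the offset. The probability that $s$ is an endpoint of a node of height $h$ is $O(1/\ell_h)$. If that node is in $\mathcal T$, then \eqref{eq:zlive}, applied to it or to its parent, gives $\ell_h\ge z_s/(4M^2\xi)$. Summing a geometric series over these $h$, the expected contribution of $s$ is $O(M^2\xi)$. By \eqref{eq:z} the total is $O(M^3\xi\eta L)=O(M^{-15}L)$.
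\end{proof}

Let $I$ be a live internal node with cut points $s_0,\dots,s_M$. Its \emph{deviation} is
\[
\dev(I)=\frac1u\max_j\Bigl|\dg Y_{s_j}-\dg Y_{s_0}-\frac jM\bigl(\dg Y_{s_M}-\dg Y_{s_0}\bigr)\Bigr| .
\]

\begin{claim}\label{claim:straight}
The sum of $\dev(I)$ over the live internal nodes is at most $3L\sqrt T$.
\end{claim}

\begin{proof}
The slope of $I=[s,s']\in\mathcal T$ is $\kappa(I)=(\dg Y_{s'}-\dg Y_s)/(u|I|)$. It lies in $[-3,3]$, because $w(I)\le2|I|$. We have $\dev(I)\le\sum_j|I_j|\,|\kappa(I_j)-\kappa(I)|$. Descend from the root through uniformly random children until a terminal node is reached. This visits each $I\in\mathcal T$ with probability $|I|/L$, and the slopes along the way form a martingale. Its squared increments have expected sum at most $9$. By the Cauchy--Schwarz inequality, its absolute increments have expected sum at most $3\sqrt T$.
\end{proof}

\medskip\noindent{\bf One round at one node.}
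Let $I$ be a live internal node of height $h$. The states $\sigma_{I_j}$ of its children are accessible from $\sigma_I$. Let $a^*$ be the route for $\sigma_I$ whose interior entries are the diagonals $\dg Y_{s_j}$ rounded to $\mathcal N_{h-1}$. Let $\mathcal E(I)$ be the set of rounds in which step (d) doubles the weight of $a^*$. (In the analysis we regard all tables as fully computed.)

\begin{claim}\label{claim:clarkson}
For every fixed offset, $\E|\mathcal E(I)|=O(M\log M)$.
\end{claim}

\begin{proof}
Condition on the children's tables and on the earlier rounds. By symmetry, one further route drawn from the weights is strictly better than all $R$ drawn routes with probability at most $1/(R+1)$. So each round multiplies the expected total weight by at most $1+1/(R+1)$. Hence $\E\,2^{|\mathcal E(I)|}\le3(7MG)^M$, and Jensen's inequality applies.
\end{proof}

Bound $V_e(j,a)$ by using the child state $\sigma_{I_j}$. By Lemma~\ref{lem:track}, both ends of each connecting term are close to the relevant point $Y_{s_{j-1}}$ or $Y_{s_j}$. For a sufficiently large constant $C'$, define
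\[
r_I=C'\lambda u\Bigl(\err(I)+\sum_j\err(I_j)\Bigr),\qquad \rho_I=C'\lambda uM^2\bigl(M^h+\dev(I)\bigr).
\]
For the route $a^*$, the $2M$ connecting terms total at most $r_I$. For the straight route, Lemma~\ref{lem:track} applies with $\Delta=M^h+\dev(I)$, so they total at most $r_I+\rho_I$.

If $e\notin\mathcal E(I)$, some candidate has delayed cost at most $F_e(a^*)$. The straight route is always a candidate. So if $\sigma_I$ is not faulty, \eqref{eq:sandwich} gives, for every $e\ge1$, a set $A=A(I,e)$ of at most $2\gamma M$ children such that
\begin{equation}\label{eq:step}
U_e(I;\sigma_I)\le\sum_{j\in A}U_{e-1}(I_j;\sigma_{I_j})+\sum_{j\notin A}U_e(I_j;\sigma_{I_j})+r_I+\rho_I\,\mathbf 1[e\in\mathcal E(I)] .
\end{equation}

\medskip\noindent{\bf Summing over the tree.}
Define target values on $\mathcal T$. Put $\val(I)=\lambda'\dist(I;\sigma_I)$ at a live leaf, $\val(I)=\lambda\dist(I;\sigma_I)$ at an irregular node, and $\val(I)=r_I+\sum_j\val(I_j)$ at a live internal node. The weights of the terminal nodes add up to $N$, and $\lambda-\lambda'\le\eta\lambda'$. So \eqref{eq:scale}, \eqref{eq:N}, \eqref{eq:state} and Claim~\ref{claim:geometry} give
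\begin{equation}\label{eq:val}
\val(\mathrm{root})\le(1+O(M^{-18}))\,\lambda'k+O(\lambda u)\sum_{I\in\mathcal T}\err(I).
\end{equation}

Let $\Phi_e(I)=\max\{U_e(I;\sigma_I)-\val(I),0\}/|I|$ be the excess per unit length. It is nonincreasing in $e$. It vanishes at terminal nodes when $e\ge1$. It never exceeds $2\lambda u$, since $\sigma_I$ is open at live nodes and $\Phi_e=0$ at irregular ones.

\begin{lemma}\label{lem:walk}
For every fixed offset, $\E\,\Phi_R(\mathrm{root})=O(M^{-15})\lambda u$.
\end{lemma}

\begin{proof}
Fix all coins of the algorithm for now. Descend $\mathcal T$ from the root through uniformly random children, carrying a counter $e$. Its initial value $e_0$ is uniform in $\{R/2+1,\dots,R\}$ and independent of the descent.

When we step from $I$ to a child in $A(I,e)$, call the step a \emph{delay} and decrease $e$ by one. On arriving at depth $iM$, for $i=1,2,\dots$, reset $e$ to $e_0-4\gamma Mi$. \emph{Abort} as soon as more than $4\gamma M$ delays have occurred since the last reset (or since the start), or we reach a node $I$ whose state $\sigma_I$ is faulty. Before an abort, a reset never increases $e$. Also $e\ge e_0-4\gamma T-1\ge1$ throughout.

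By \eqref{eq:step} and monotonicity in $e$, the current value $\Phi_e(I)$ is at most the expected next value plus $\mathbf 1[e\in\mathcal E(I)]\rho_I/|I|$. The final value is $0$ without an abort and at most $2\lambda u$ with one.

Each step is a delay with conditional probability at most $2\gamma$. By the Chernoff bound, the delays cause an abort with probability at most $T\exp(-\gamma M/2)$.

The descent passes through a given node $I$ with probability $|I|/L$, independently of $e_0$. If there has been no abort by then, $e_0-e$ lies in a set of $4\gamma M+1\le M$ integers determined by the depth of $I$. So we are at $I$, with no abort and with $e\in\mathcal E(I)$, with probability at most $\frac{|I|}L\cdot\frac{2M|\mathcal E(I)|}R$. Altogether,
\[
\Phi_R(\mathrm{root})\le2\lambda u\Bigl(T\exp(-\gamma M/2)+\sum_{I:\ \sigma_I\text{ faulty}}\frac{|I|}L\Bigr)+\frac{2M}{RL}\sum_I\rho_I|\mathcal E(I)| .
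\]

Now average over the coins. The first term becomes $M^{-\omega(1)}\lambda u$ by \eqref{eq:fault}. Claim~\ref{claim:straight} gives $\sum_I\rho_I=O(\lambda uLM^2\sqrt T)$, as the terms $M^h$ add up to at most $TL/G$. By Claim~\ref{claim:clarkson}, the second term then has expectation
\[
O\bigl(M^4\log M\cdot\sqrt T/R\bigr)\lambda u=O(M^{-16}\log^2M)\,\lambda u.\qedhere
\]
\end{proof}

We have $Z_2\le\val(\mathrm{root})+L\,\Phi_R(\mathrm{root})$, and $\lambda Lu=O(\lambda'k)$ by \eqref{eq:scale}. Combine \eqref{eq:val}, Claim~\ref{claim:geometry} and Lemma~\ref{lem:walk} with Markov's inequality. With probability at least $0.95$, the output is at most $(1+O(M^{-15}))\lambda'k$. Together with Lemma~\ref{lem:sound}, this proves part 1 of Theorem~\ref{thm:refine}.

\subsection{Time complexity of the refinement algorithm}

We prove part 2 of Theorem~\ref{thm:refine}. Step 1 takes $m^{O(1)}$ steps. The numbers of fronts, grid diagonals, nodes, states and rounds are $m^{O(1)}$, and a state has at most $(7MG)^M\le m$ routes. So everything apart from the calls to $\new$ takes $m^{O(1)}$ steps and calls to $\old$.

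Every point we use has its position in $[p_0,p_1]$ and its diagonal in $[-10k,10k]$. An optimal path visits all these positions, on diagonals in $[-k,k]$. So any two points we use are at distance at most $11k+k+11k=23k$.

The oracle $\new$ is called only on open states of leaves. Such a state has distance at most $2\lambda uG=O(\alpha k/m)$, which is below $k/\sqrt m$. A leaf has $O(LG)$ open states. So the sum of $\dist+1$ over one leaf is $O(\alpha G^2k)\le m^{\mu}k$.

Let $Q(h,e)$ be the maximum number of leaves at which $\new$ is called in order to compute rounds $0,\dots,e$ of a node of height $h$. Then $Q(h,0)=0$ and $Q(0,e)\le1$. Those rounds need all children up to round $e-1$, and only $q$ children up to round $e$. Thus
\[
Q(h,e)\le M\,Q(h-1,e-1)+q\,Q(h-1,e).
\]
By induction $Q(h,e)\le(q+1)^hM^e$. Hence $Q(T,R)\le m^{\log(q+1)/\log M+10\gamma}=m^{O(\mu)}$. This completes the proof of Theorem~\ref{thm:refine}. \qed

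\section{A coarse approximation}\label{sec:coarse}

\begin{theorem}\label{thm:coarse}
With high probability, an $\alpha$-approximation of $k=\dist(P,P')$ can be computed in $(k+1)\,n^{O(1/\log\log n)}$ steps.
\end{theorem}

We may assume that $P'$ is ahead of $P$. Split $[\pos P,\pos P']$ recursively into at most $b$ nearly equal parts, down to intervals of length $1$. The resulting tree has height $H\le\lceil\log n/\log b\rceil$. Following \cite{AKO10}, define $E(v,d)$ for a node $v$ and a diagonal $d$. At a leaf $[p-1,p]$ it is the indicator of $x_p\ne y_{p+d}$. At an internal node,
\begin{equation}\label{eq:E}
E(v,d)=\min_{d'\in\mathbb Z}\Bigl(|d-d'|+\sum_{c\text{ a child of }v}E(c,d')\Bigr).
\end{equation}
The function $E(v,\cdot)$ is integer-valued and $1$-Lipschitz. One equality query decides whether $E(v,d)=0$.

\begin{lemma}\label{lem:tree}
Let $v=[p,p']$ be the root and let $k'=\dist((p,d),(p',d))$. Then $k'/2\le E(v,d)\le b\lceil\log n\rceil k'$.
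\end{lemma}

\begin{proof}
The first inequality follows by induction: move to diagonal $d'$, cross the children, and move back. For the second, fix an optimal alignment and cut it where it first reaches each position. At each internal node, choose for $d'$ the diagonal of the alignment at the left end of the node. Suppose the alignment pays $t$ within this node. Then each internal child pays at most $t$ to change its diagonal. Each leaf child also pays at most $t$, since it matches when $t=0$. So each level contributes at most $bk'$.
\end{proof}

Let $v$ be the root and let $\widehat E$ be a $2$-approximation of $E(v,\dg P)$. Put $\Delta=|\dg P-\dg P'|\le k$. Since $|k-k'|\le\Delta$, the number $2\widehat E+\Delta$ is an $\alpha$-approximation of $k$.

It remains to approximate $E$ in time proportional to its value. Let $\delta=1/\log^2n$. A \emph{$\lambda$-test} for $(v,d,\tau)$, where $\tau>0$, answers ``heavy'' if $E(v,d)\ge\tau$ and ``light'' if $\lambda E(v,d)<\tau$. It has \emph{rate} $f$ if it takes $O(1)+f\min\{E(v,d),\tau\}$ steps. All guarantees below hold with high probability.

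\begin{lemma}\label{lem:trial}
Suppose that the children of $v$ have $\lambda$-tests of rate $f$, where $1\le\lambda\le2$. Write $E=E(v,d)$. Given $K\ge1$, a \emph{trial} of $fK\log^{O(1)}n+b^{O(1)}$ steps either fails or returns a number $Y$ with $E\le Y\le\lambda E+O(\delta K)$. It does not fail if $K\ge4E$.
\end{lemma}

\begin{proof}
Let $\tau_i=(1+\delta)^i\delta K/b$, and let $i_*=\log^{O(1)}n$ be the first index with $\tau_{i_*}\ge6K$. The \emph{contenders} are the diagonals $d'$ with $|d'-d|\le K$ for which $d'-d$ is a multiple of $\lceil\tau_0\rceil$. There are $O(b/\delta)$ of them. Each has a counter $Z(d')$, initially $0$. Let $Q$ be a sufficiently large power of $\log n$. For $i=0,\dots,i_*-1$, do the following.
\begin{enumerate}
\item Divide $[d-K,d+K]$ into half-open cells of length $\delta\tau_i$. In each cell that contains a surviving contender, pick one such contender $r$.
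\item For each such cell, sample every child $c$ independently with probability $\pi_i=\min\{1,Q\tau_i/K\}$, and test $(c,r,\tau_i)$ for the sampled children. For each answer ``heavy'', add $\delta\tau_i/\pi_i$ to the counters of all survivors in the cell.
\item Discard the contenders with $Z(d')>4K$.
\end{enumerate}

Fix a survivor $d'$ at level $i$. By the Lipschitz property, a sampled child is reported heavy if $E(c,d')\ge\tau_{i+1}$, and light if $\lambda E(c,d')<(1-2\delta)\tau_i$. These two conditions do not depend on the sample. When $\pi_i<1$, each answer adds at most $\delta K/Q$. By Chernoff bounds, the increase of $Z(d')$ at level $i$ therefore lies between
\[
\delta\tau_i\,|\{c:E(c,d')\ge\tau_{i+1}\}|\qquad\text{and}\qquad\delta\tau_i\,|\{c:\lambda E(c,d')\ge(1-2\delta)\tau_i\}|,
\]
up to a factor $1\pm\delta$ and an additive term $\delta K/i_*$. Now $\delta\tau_i=\tau_{i+1}-\tau_i$ and $b\tau_0=\delta K$. Summing over the levels below $i$, for a contender that took part in all of them, gives
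\begin{equation}\label{eq:counter}
(1-O(\delta))\sum_c\min\{E(c,d'),\tau_i\}-O(\delta K)\ \le\ Z(d')\ \le\ (\lambda+O(\delta))\sum_cE(c,d')+O(\delta K).
\end{equation}

In particular, every survivor at the start of level $i$ has $\sum_c\min\{E(c,d'),\tau_i\}\le5K$. This is the reason for testing a survivor: the corresponding sum over the sampled children has mean at most $5Q\tau_i$, and so is $O(Q\tau_i)$ with high probability. There are $O(K/(\delta\tau_i))$ cells. Hence a level takes $O(fKQ/\delta)+b^{O(1)}$ steps, as required.

Since $\tau_{i_*}>5K$, no term in \eqref{eq:counter} is truncated for a final survivor. Let $Y$ be the minimum of $|d-d'|+Z(d')$ over the final survivors, plus a sufficiently large constant times $\delta K$. Then $Y\ge E$. Return $Y$ if there is a survivor and $Y\le K$, and fail otherwise.

Suppose that $E\le K$, as is the case whenever $Y$ is returned. Then some contender is within $\tau_0$ of the minimizer in \eqref{eq:E}, and its objective value is at most $E+(b+1)\tau_0$. By \eqref{eq:counter} it survives, and $Y\le\lambda E+O(\delta K)$. If $K\ge4E$, this is at most $K$.
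\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coarse}]
We construct $(1+O(\delta h))$-tests for nodes of height at most $h$, by induction on $h$. Write $E=E(v,d)$. One equality query settles the test if $v$ is a leaf, if $E=0$, or if $\tau\le1$. Otherwise run trials with $K=1,2,4,\dots$. When a trial first returns a value $Y$, answer ``heavy'' exactly if $Y\ge\tau$. If a trial with $K\ge4\tau$ fails before that, then $E>\tau$, so answer ``heavy''.

Every trial that is run has $K\le8\min\{E,\tau\}$. So a returned $Y$ is a $(\lambda+O(\delta))$-approximation of $E$, and the rates satisfy $f_h\le f_{h-1}\log^{O(1)}n+b^{O(1)}$. Hence
$f_H\le b^{O(1)}(\log n)^{O(H)}=n^{O(1/\log\log n)}$, and all factors stay below $2$.

At the root, if $E>0$, run the trials until one returns, and let $\widehat E$ be its value. This takes $O(f_HE)$ steps, and $E\le\alpha k$ by Lemma~\ref{lem:tree}. The whole computation relies on polynomially many Chernoff bounds, so all of them hold with high probability.
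\end{proof}

\section{Summing up and applications}\label{sec:sum}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $J$ be the least integer with $(1+\eta/2)^J\ge\alpha$, and let $D=\lceil2\log n/\log m\rceil$. Then
\[
J=O(M^{12}\log^2M),\qquad D=O(M^{13}),\qquad D\zeta=O(M^{-2}).
\]
For $0\le j\le J$ and $0\le h\le D$ we define an algorithm $\mathcal A(j,h)$. It is meant for pairs at distance at most $23^{J-j}m^{h/2}$, and its factor is
\[
\lambda(j,h)=(1+1/M)(1+\eta/2)^{J-j}(1+\zeta)^h .
\]
Let $\mathcal A(0,h)$ be the coarse algorithm. For $j\ge1$, let $\mathcal A(j,0)$ be the exact algorithm; it takes $m^{O(1)}$ steps, as $23^J\le m$. For $j,h\ge1$, let $\mathcal A(j,h)$ return the median of $O(\log n)$ runs of \emph{Refine} with
\[
\old=\mathcal A(j-1,h),\qquad \new=\mathcal A(j,h-1).
\]
Both factors lie in $[1+1/M,4\alpha]$, and their ratio is $(1+\eta/2)(1+\zeta)\le1+\eta$. The ranges of distances are those required by Theorem~\ref{thm:refine}.

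Each run stores the answers of its subcalls, and the subcalls use their own coins. So the run behaves as if $\old$ and $\new$ were functions drawn in advance. For the analysis, replace every incorrect answer of a subcall by the true distance. Then Theorem~\ref{thm:refine} applies, and each median is correct with high probability. The count below shows that there are polynomially many calls. So with high probability no replacement takes place.

Let $(k+1)F(j,h)$ bound the number of steps of $\mathcal A(j,h)$ on a pair at distance $k$. Theorem~\ref{thm:refine} gives
\[
F(j,h)\le m^{O(1)}F(j-1,h)+m^{O(\mu)}F(j,h-1).
\]
With Theorem~\ref{thm:coarse}, this yields
\[
F(J,D)\le2^{J+D}\,m^{O(J)}\,m^{O(\mu D)}\,n^{O(1/\log\log n)}=n^{O(\mu)},
\]
because $m^D\le n^3$ and $J\log m=O(\log n\cdot\log^3M/M)$. Finally, $m^{D/2}\ge n$ and $\lambda(J,D)\le1+2/M\le1+2\varepsilon_n$. So we run $\mathcal A(J,D)$ on the points $(0,0)$ and $(|x|,|y|-|x|)$.
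\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apps} from Theorem~\ref{thm:main}]
Write $\varepsilon=\varepsilon_n$. In each part, an equality query will take polylogarithmic time. Choose $\Gamma=n^{O(\mu)}$ so that a run of Theorem~\ref{thm:main} at distance $k$ takes time at most $\Gamma(k+1)$, with high probability.

\smallskip\emph{Dynamic strings.}
Store both strings in persistent balanced trees with Karp--Rabin fingerprints \cite{KR87}. This supports updates, and equality queries on any earlier version, in polylogarithmic time. After each update, start a run on the current version unless one is in progress. Then advance the run in progress by $\lceil\Gamma/\varepsilon\rceil$ units of time. Report $Z+t$, where $Z$ is the output of the last finished run and $t$ is the number of updates made since the version on which it ran.

Let $k_1$ be the distance in that version. The run finished $t_1\le\varepsilon(k_1+1)$ updates after it began. If a later run is in progress, it works at distance at most $k_1+t_1+1$ and has used $t-t_1$ portions of time without finishing. Thus $t-t_1\le\varepsilon(k_1+t_1+2)$, and so $t\le3\varepsilon(k_1+2)$. Since $t$ is an integer and $\varepsilon$ is small, $t\le6\varepsilon k_1$. The current distance is within $t$ of $k_1$, so $Z+t$ is a $(1+O(\varepsilon))$-approximation of it.

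Each run uses fresh coins on a version that is fixed before the run starts. Until the first false fingerprint match, the execution coincides with one that uses an error-free equality oracle, and that execution is independent of the fingerprints. So a union bound covers adaptively chosen updates as well.

\smallskip\emph{Static strings.}
A suffix tree with lowest common ancestor queries answers equality and longest common extension queries in constant time, after $O(n)$ preprocessing \cite{Far97,HT84}. In time $O(n)$, the algorithm of \cite{LV88} either finds $k$ or shows that $k>\sqrt n$. In the second case $\Gamma(k+1)=k^{1+o(1)}$.

\smallskip\emph{Pattern matching.}
Use the same preprocessing. For each power of two $K\le2n$, let $g=\max\{1,\lfloor\varepsilon K\rfloor\}$. Estimate $\ED(x,y(i..j'])$ for all multiples $i\le j'$ of $g$ with $\bigl|j'-i-|x|\bigr|\le2K$, abandoning a run after time $\Gamma(2K+1)$. There are $O(n/(\varepsilon^2K))$ such pairs, so the total time is $n^{1+O(\mu)}$.

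For each $j$, output the least value of $Z+(j-j')$ over all $K$ and all finished runs, with output $Z$, that have $j'=g\lfloor j/g\rfloor$. This is at least $k_j=\min_i\ED(x,y(i..j])$. Now take the least $K\ge k_j$, and round both ends of an optimal substring down to multiples of $g$. This raises the distance by at most $2(g-1)\le4\varepsilon k_j$. The run on the rounded pair therefore finishes, and it yields a value of at most $(1+O(\varepsilon))k_j$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AKO10} A.~Andoni, R.~Krauthgamer and K.~Onak. Polylogarithmic approximation for edit distance and the asymmetric query complexity. FOCS 2010.

\bibitem{AN20} A.~Andoni and N.~S.~Nosatzki. Edit distance in near-linear time: it's a constant factor. FOCS 2020.

\bibitem{BI18} A.~Backurs and P.~Indyk. Edit distance cannot be computed in strongly subquadratic time (unless SETH is false). \emph{SIAM J. Comput.} 47(3), 2018.

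\bibitem{BR20} J.~Brakensiek and A.~Rubinstein. Constant-factor approximation of near-linear edit distance in near-linear time. STOC 2020.

\bibitem{BCFN22} K.~Bringmann, A.~Cassis, N.~Fischer and V.~Nakos. Improved sublinear-time edit distance for preprocessed strings. ICALP 2022.

\bibitem{CDGKS20} D.~Chakraborty, D.~Das, E.~Goldenberg, M.~Kouck\'y and M.~Saks. Approximating edit distance within constant factor in truly sub-quadratic time. \emph{J. ACM} 67(6), 2020. Preliminary version in FOCS 2018.

\bibitem{CKM20} P.~Charalampopoulos, T.~Kociumaka and S.~Mozes. Dynamic string alignment. CPM 2020.

\bibitem{Cla95} K.~L.~Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. \emph{J. ACM} 42(2), 1995.

\bibitem{Far97} M.~Farach. Optimal suffix tree construction with large alphabets. FOCS 1997.

\bibitem{GRS20} E.~Goldenberg, A.~Rubinstein and B.~Saha. Does preprocessing help in fast sequence comparisons? STOC 2020.

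\bibitem{GK25} E.~Gorbachev and T.~Kociumaka. Bounded edit distance: optimal static and dynamic algorithms for small integer weights. STOC 2025.

\bibitem{HT84} D.~Harel and R.~E.~Tarjan. Fast algorithms for finding nearest common ancestors. \emph{SIAM J. Comput.} 13(2), 1984.

\bibitem{KR87} R.~M.~Karp and M.~O.~Rabin. Efficient randomized pattern-matching algorithms. \emph{IBM J. Res. Dev.} 31(2), 1987.

\bibitem{KMS23} T.~Kociumaka, A.~Mukherjee and B.~Saha. Approximating edit distance in the fully dynamic setting. FOCS 2023.

\bibitem{KS20} M.~Kouck\'y and M.~Saks. Constant factor approximations to edit distance on far input pairs in nearly linear time. STOC 2020.

\bibitem{LV88} G.~M.~Landau and U.~Vishkin. Fast string matching with $k$ differences. \emph{J. Comput. Syst. Sci.} 37(1), 1988.

\bibitem{MR26} X.~Mao and A.~Rubinstein. Approximation schemes for edit distance and LCS in quasi-strongly subquadratic time. arXiv:2603.29702, 2026.

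\bibitem{OAI26} OpenAI. An almost-linear approximation scheme for edit distance. Preprint, September 2026. \url{https://github.com/openai/math}.

\bibitem{WF74} R.~A.~Wagner and M.~J.~Fischer. The string-to-string correction problem. \emph{J. ACM} 21(1), 1974.

\end{thebibliography}
\end{document}
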